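\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{remar}[equation]{Remark}
\newenvironment{remark}{\begin{remar}\rm}{\end{remar}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CB}{{\cal B}}
\newcommand{\CG}{{\cal G}}
\newcommand{\CH}{{\cal H}}
\newcommand{\CS}{{\cal S}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\Dd}{{\rm Diff}_{\partial}(D^4)}
\newcommand{\Eu}{{\rm Eu}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oin}{\omega^{\rm in}}
\newcommand{\oout}{\omega^{\rm out}}
\newcommand{\bp}{\noindent{\sc Proof: }}
\newcommand{\eop}{\nopagebreak\hspace*{\fill}$\diamond$\medskip}

\title{Splitting formulae for the Kontsevich classes and exponential growth of the rational homotopy of $\Diff(S^4)$}
\author{Claude}
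\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
M.~Kontsevich associated a characteristic class of disc bundles with each cycle of his graph complex. T.~Watanabe showed that the classes of trivalent cycles are non-zero for bundles of $4$-discs, and thus disproved the four-dimensional Smale conjecture.

We compute the Kontsevich classes after two operations on such bundles: inserting one family at a moving point of another one, and moving the point at infinity. Our formulae imply that the rank of $\pi_n(\Diff(S^4))$ is positive for every $n\geq 44$, and that it grows at least exponentially with $n$.

\medskip
\noindent{\bf Keywords:} diffeomorphism groups, $4$-sphere, configuration space integrals, graph complexes, Grothendieck-Teichm\"uller Lie algebra\\
{\bf A.M.S. subject classification:} 57S05 57K40 55R80 57R20 18G85
\end{abstract}

\tableofcontents

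\section{Introduction}

In 1983, Allen Hatcher proved the Smale conjecture, which states that $\Diff(S^3)$ has the homotopy type of $O(4)$ \cite{hat}. One dimension higher, $\Diff(S^4)$ has the homotopy type of $O(5)\times\Dd$, where $\Dd$ is the group of diffeomorphisms of the $4$-disc that are the identity near the boundary. In \cite{kon}, Maxim Kontsevich used configuration space integrals to turn the cycles of a complex of graphs into characteristic classes of framed disc bundles. In 2018, Tadayuki Watanabe proved that every non-zero cycle of {\em trivalent\/} graphs gives a non-zero class for bundles of $4$-discs \cite{wat,watadd}. There are such cycles with $4$, $10$ and $18$ vertices, so that $\pi_n(\Dd)\otimes\QQ\neq0$ for $n=1$, $4$ and $8$. These cycles come from computations in a finite range. As far as I know, it has remained open whether $\Diff(S^4)$ has non-zero rational homotopy in infinitely many degrees, and whether any Kontsevich class beyond the trivalent ones is non-zero in dimension four. The methods of Kupers and Randal-Williams \cite{krw}, and the families that Botvinnik and Watanabe associate with graphs of higher valence \cite{bw}, require larger dimensions.

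In this article, we answer both questions. The rank of $\pi_n(\Diff(S^4))$ is positive for all $n\geq44$, and it exceeds $1.07^n$ for large $n$. See Theorem~\ref{thgrowth}. This follows from Theorem~\ref{mainth}, which says that the graph classes realised by bundles of $4$-discs are stable under two operations, the Lie bracket and a secondary operation $\nabla_2$. From two of the Watanabe families, these operations produce a free Lie algebra on two generators.

Our tool for the bracket is the idea on which Christine Lescop based her splitting formulae for rational homology $3$-spheres \cite{les}, after Kuperberg and Thurston \cite{kt}. When a piece of a manifold is replaced, she normalizes the propagators simultaneously, so that they agree wherever this makes sense and split between the piece and its exterior \cite[Propositions~3.3 and~5.1]{les}. We do this for a ball whose centre runs through a whole family of $4$-manifolds. The only term of the splitting is then the analogue of her form $\omega(p^i)$. This term does not appear in her final formulae, and here it produces the bracket. The operation $\nabla_2$ is realised by letting the point at infinity, with its frame, run over the frame bundle of a family of $4$-spheres.

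Several ingredients are due to others. To the best of my recollection, the bracket of two families was defined by A.~Kupers, and a formula for its Kontsevich classes was announced in lectures by X.~Chen, as joint work with R.~Koytcheff and Kupers. No priority is claimed for that formula, and our proof does not depend on their work. The operator $\nabla_2$ is a differential in a spectral sequence of Khoroshkin, Willwacher and \v{Z}ivkovi\'c \cite{kwz}, and Lemma~\ref{lemziv} is due to \v{Z}ivkovi\'c \cite{ziv}. The relation between the Euler class and the addition of an edge appears in \cite{kw}. Chan, Galatius and Payne drew exponential growth from the theorems of Willwacher and Brown for moduli spaces of curves \cite{cgp}. What I believe to be new is the geometric realisation of $\nabla_2$, and Theorem~\ref{thgrowth}.

The statements are given in Section~\ref{secsta}. Section~\ref{secske} reduces the first two parts of Theorem~\ref{mainth} to a normalization, which is carried out in Section~\ref{secnorm}. Section~\ref{secprel} contains the Stokes formula, and Section~\ref{secinf} proves the third part. Theorem~\ref{thgrowth} is deduced in Section~\ref{secgrt}.

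\section{Statement of the main result}
\label{secsta}

\subsection{The graph complex}

Coefficients are real. For a finite set $V$, let $\Lambda_V$ be the exterior algebra on generators $e_{ab}=e_{ba}$, for $a\neq b$ in $V$. Set $e_{aa}=0$. A {\em graph\/} with vertex set $V$ is a monomial of $\Lambda_V$. Thus it has neither loops nor multiple edges, and its edges are ordered up to even permutations. Let $\CG$ be the direct sum, over $v\geq1$, of the coinvariants of $\Lambda_{\{1,\dots,v\}}$ under the permutations of the vertices. A graph vanishes in $\CG$ if one of its automorphisms is odd on the edges.

Let $\partial_{ab}$ be the left derivative with respect to $e_{ab}$. Let $q_{ab}$ be the algebra morphism that identifies $a$ with $b$, and let $o_a$ be the one that maps all the $e_{ab}$ to $0$ and forgets the vertex $a$. Set
$$\partial=\sum_{\{a,b\}}q_{ab}\partial_{ab}-\sum_a o_a\sum_{b\neq a}\partial_{ab}\qquad\mbox{and}\qquad \partial'=\sum_{\{a,b\}}\partial_{ab}.$$
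So $\partial$ contracts an edge or removes a univalent vertex, and $\partial'$ deletes an edge. Both square to zero. Their transposes on the dual $\CG^*$ are denoted by $\delta$ and $\nabla$.

For a non-empty subset $S$ of $V$, consider the algebra morphism $\Lambda_V\to\Lambda_{V/S}\otimes\Lambda_S$ that maps $e_{ab}$ to $1\otimes e_{ab}$ if $a,b\in S$, and to $e_{[a][b]}\otimes1$ otherwise. Write $\Gamma/S\otimes\Gamma_S$ for the image of a graph $\Gamma$. For $\alpha,\beta\in\CG^*$, set
$$(\alpha\bullet\beta)(\Gamma)=\sum_S\alpha(\Gamma/S)\beta(\Gamma_S),\qquad[\alpha,\beta]=\alpha\bullet\beta-(-1)^{|\alpha||\beta|}\beta\bullet\alpha,$$
where $|\alpha|$ is the parity of the number of edges. Then $(\CG^*,\delta)$ is the full differential graded Lie algebra of Kontsevich \cite[Section~3]{wil}. The above morphisms map generators to generators, so they commute with $\partial'$. Hence $\nabla$ is an odd derivation of the bracket.

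A connected graph with $v$ vertices and $e$ edges has a {\em loop number\/} $g=e-v+1$, a {\em degree\/} $k=2v-2-e$, and a {\em dimension\/}
$$j=3e-4v=2g-4-k.$$
The linear forms that vanish on the disconnected graphs are stable under $\delta$, $\nabla$ and the bracket. Let $\CH=\oplus\,\CH^k_g$ be their bigraded cohomology. The bracket adds the degrees and the loop numbers.

\begin{theorem}[Willwacher {\cite[Proposition 3.4, Theorem 1.1]{wil}}]
\label{thwil}
The homology of the complex of connected graphs is the direct sum of the homology of the subcomplex of graphs with all valences at least $3$, and of the lines spanned by the polygons with $5,9,13,\dots$ edges. Furthermore, $\CH^k=0$ for $k<0$, and the Lie algebra $\CH^0$, graded by $g$, is the Grothendieck-Teichm\"uller Lie algebra $\mathfrak{grt}_1$ graded by the weight.
\end{theorem}

In particular, apart from the polygons, whose dimensions are negative, $\CH^k_g$ vanishes unless $0\leq k\leq g-3$.

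\begin{theorem}[Brown \cite{bro}]
\label{thbro}
The Lie algebra $\mathfrak{grt}_1$ contains a free Lie algebra on elements $\sigma_3,\sigma_5,\sigma_7,\dots$ of weights $3,5,7,\dots$
\end{theorem}

\subsection{The secondary operation $\nabla_2$}

Let $h:\Lambda_V\to\Lambda_{V\sqcup\{p\}}$ be the algebra morphism such that $h(e_{ab})=e_{ab}-e_{ap}-e_{bp}$.

\begin{lemma}[\cite{ziv}]
\label{lemziv}
On $\CG$, we have $\partial h-h\partial=2\partial'$.
\end{lemma}
\bp
The chain rule gives $\partial_{ab}h=h\partial_{ab}$ and $\partial_{ap}h=-h\sum_b\partial_{ab}$. Since $q_{ab}$ commutes with $h$ on the monomials without $e_{ab}$, and since $q_{ap}h=ho_a$, the contraction terms of $\partial h$ add up to $h\partial$. The term that removes a vertex $a\in V$ vanishes, because $(\sum_{b\in V}\partial_{ab}+\partial_{ap})h=0$. The term that removes $p$ is $o_ph\sum_a\sum_b\partial_{ab}=2\partial'$.
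\eop

Therefore $\delta\nabla=-\nabla\delta$, and $\nabla$ maps cocycles to coboundaries. For a cocycle $\alpha$ of $\CG^*$, choose $\alpha'$ such that $\delta\alpha'=\nabla\alpha$, and set
$$\nabla_2[\alpha]=[\nabla\alpha'].$$
The form $\nabla\alpha'$ is a cocycle, and its class is independent of $\alpha'$ by the lemma. It vanishes when $\alpha=\delta\gamma$, since we may then take $\alpha'=-\nabla\gamma$. So $\nabla_2$ is well-defined on the cohomology of $\CG^*$. It maps $\CH^k_g$ to $\CH^{k-3}_{g+2}$, and it raises the dimension by $7$.

\subsection{The Kontsevich classes}

A {\em family\/} is a smooth bundle $E\to B$ over a compact oriented manifold, with fibre $\RR^4$ and structure group $\Dd$, equipped with a framing of its vertical tangent bundle that is standard outside $D^4$. The subbundle with fibre $D^4$ is the {\em core\/} of $E$. Cores of other radii are allowed, since they can be rescaled. Let $\CB$ be the classifying space of families. It fibres over $B\Dd$ with fibre $\Omega^4SO(4)$, all of whose homotopy groups are finite.

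Let $C_V(E)\to B$ be the fibrewise Fulton-MacPherson compactification of the space of injections of $V$ into a fibre, relative to the point $\infty$. See \cite{sin,watadd}. It is a compact manifold with corners, and the maps that forget points are smooth. For a vector space $T$, let $\CS_V(T)$ be the compactified space of injections of $V$ into $T$ modulo translations and positive homotheties.

On the fibrewise boundary of $C_2(E)=C_{\{x,y\}}(E)$, the limit of the direction of $y-x$ defines the {\em Gauss map\/} $G$ to $S^3$. This direction is read in the framing when the points collide, and in $\RR^4$ when one of them goes to infinity. Let $\mu$ be the homogeneous volume form of $S^3$ with volume $1$. For a variable non-zero vector $u$, its pull-back under $u/|u|$ is denoted by $\mu(u)$. Note that $\mu(-u)=\mu(u)$.

A {\em propagator\/} is a closed $3$-form $\omega$ on $C_2(E)$, invariant under the exchange of the two points, which restricts to $G^*\mu$ on the fibrewise boundary. For a graph $\Gamma$ with vertex set $V$, let $I_\omega(\Gamma)$ be the form on $B$ obtained by replacing each $e_{ab}$ with $\omega(x_a,x_b)$ and integrating along the fibres of $C_V(E)$. Its degree is $3e-4v$.

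Following Kontsevich, every cycle $c$ of $(\CG,\partial)$ gives a closed form $I_\omega(c)$, whose class does not depend on $\omega$. This is recalled in Section~\ref{secprel}. We get a characteristic class $I(c)\in H^*(\CB)$. For $j\geq 1$ and $b\in H_j(\CB)$, let $Z(b)$ be the cohomology class of $\CG^*$ that maps $c$ to $\langle I(c),b\rangle$, and let $z(b)\in\CH$ be its restriction to the connected graphs. For a family $E$ over a closed manifold, we also write $Z(E)$ and $z(E)$. The homology of $\CG$ is freely generated, under disjoint union, by that of the connected graphs, and $I$ maps disjoint unions to products. So $Z(E)=z(E)$ when the base is a sphere. Set
$$R_j=z(H_j(\CB))\qquad\mbox{and}\qquad R=\oplus_{j\geq1}R_j\subset\CH.$$
The summand $\CH^{j-2}_{j+1}$ is dual to the space of cycles of connected trivalent graphs with $2j$ vertices.

\begin{theorem}[Watanabe \cite{wat,watadd}]
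\label{thwat}
For every $j\geq2$, the projection from $R_j$ to $\CH^{j-2}_{j+1}$ is onto.
\end{theorem}

We shall only use it for $j=2$ and $j=5$.

\subsection{Statement of the theorems}

\begin{theorem}
\label{mainth}
Let $i$ and $j$ be positive integers.
\begin{enumerate}
\item The space $R_j$ is spanned by the $z(E)$ for the families $E$ over $S^j$. Its dimension is at most the rank of $\pi_{j-1}(\Dd)$.
\item $[R_i,R_j]\subset R_{i+j+4}$.
\item $\nabla_2(R_j)\subset R_{j+7}$.
\end{enumerate}
\end{theorem}

The following consequence is proved in Section~\ref{secgrt}.

\begin{theorem}
\label{thgrowth}
Define integers $f_g$ by $\prod_{g\geq1}(1-t^g)^{f_g}=1-t^3-t^8$. For every $g\geq8$, the groups
$$\pi_{2g-5}(\Dd)\qquad\mbox{and}\qquad\pi_{2g-12}(\Dd)$$
have rank at least $f_g$. In particular, $\pi_n(\Diff(S^4))\otimes\QQ$ is non-zero for every $n\geq44$, and its dimension is at least $1.07^n$ for all large $n$.
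\end{theorem}

\section{Sketch of the proof of Theorem~\ref{mainth}}
\label{secske}

Fix two families $E_1\to B_1$ and $E_2\to B_2$ over closed manifolds. Fix a smooth function $r:E_i\to[1,\infty[$ that equals $1$ on the core, is a non-decreasing function of $|x|$ outside it, and equals $|x|$ when $|x|\geq2$. Fix smooth non-decreasing functions $\chi$ and $\psi$ from $[0,\infty]$ to $[0,1]$ such that
$$\chi(t)=0,\;\;\psi(t)=t\;\;\mbox{ for }t\leq\tfrac12,\qquad\chi(t)=\psi(t)=1\;\;\mbox{ for }t\geq1.$$
Using an exponential map, choose for every $p\in E_1$ an embedding $\phi_p$ of the disc of radius $2$ into the fibre of $p$, which depends smoothly on $p$, such that $\phi_p(0)=p$, the derivative of $\phi_p$ at $0$ is a positive multiple of the framing, and
$$\phi_p(u)=p+|p|u/8\qquad\mbox{when }|p|\geq2.$$

Let $\eta>0$ be small, and set $Q_1=\{p\in E_1\,;\,r(p)\leq8/\eta\}\times B_2$. Define a bundle over $Q_1$ as follows. Its fibre over $(p,b_2)$ is obtained from the fibre of $p$ by replacing $\phi_p(\eta D^4)$ with the core of $E_2$ over $b_2$. A point $x$ of $E_2$ over $b_2$ such that $1\leq|x|\leq2/\eta$ is identified with $\phi_p(\eta x)$.

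Define the {\em depth\/} $\rho$ on the fibre of $p$ by $\rho(\phi_p(u))=\psi(|u|)$, and on the new fibre by $\rho(x)=\psi(\eta\,r(x))$ for $x\in E_2$. In both cases, $\rho=1$ elsewhere. The two definitions agree where $\rho\geq2\eta$.

Over $\partial Q_1=S^3\times B_1\times B_2$, the fibre is $\RR^4$, in which the unit discs centred at $0$ and at $p$ are replaced by the two cores. Define $Q_2$ by exchanging the roles of $E_1$ and $E_2$. The fibre over $p\in\partial Q_1$ and the fibre over $-p\in\partial Q_2$ differ by a translation. Translations extend to the compactifications and preserve $G$. So we may shift the origin over $Q_i$ by a vector that equals $p/2$ on $\partial Q_i$, and glue the two bundles. Orient both $Q_i$ as (fibre)$\times B_1\times B_2$. Since $p\mapsto-p$ preserves the orientation of $S^3$, we get a bundle over the closed oriented manifold
$$Q=Q_1\cup(-Q_2),\qquad\dim Q=\dim B_1+\dim B_2+4.$$
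Its class in the homology of $B\Dd$ does not depend on $\eta$.

For a small $\eps>0$, consider the following form on pairs of distinct non-zero vectors:
$$\mu_\eps(u,u')=\mu\left(\chi\Big(\frac{|u'|}{\eps|u|}\Big)u'-\chi\Big(\frac{|u|}{\eps|u'|}\Big)u\right).$$
It is pulled back from the quotient by the homotheties, and it equals $\mu(u')$ when $|u|\leq\eps|u'|/2$. Here is the key proposition. It is proved in Section~\ref{secnorm}.

\begin{proposition}
\label{propnorm}
After rescaling the families, there exist propagators $\omega_1$ of $E_1$ and $\omega_2$ of $E_2$, and, for every small $\eps>0$, closed $3$-forms $\oin_2$ on $C_{\{x,y\}}(E_2)$, $\oout_1$ on $C_{\{p,x,y\}}(E_1)$ and $\nu_1$ on $C_{\{p,y\}}(E_1)$, the first two being symmetric in $x$ and $y$, with the following properties.
\begin{enumerate}
\item These forms are bounded independently of $\eps$. When $\eps\to0$, they converge at every interior point to $\omega_2(x,y)$, $\omega_1(x,y)$ and $\omega_1(p,y)$, respectively.
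\item $\oin_2=\mu_\eps(x,y)$ if $r(x),r(y)\geq2$, and $\oin_2=\mu(y)$ if $r(x)\leq\eps\,r(y)/2$.
\item $\oout_1=\nu_1(p,y)$ if $\rho(x)\leq\eps\rho(y)/2$. If $x=\phi_p(u)$ and $y=\phi_p(u')$ with $|u|,|u'|\leq\eps/4$, then $\oout_1=\mu_\eps(u,u')$ and $\nu_1=\mu(u')$.
\item When $\eta<\eps^2/16$, the bundle over $Q_1$ has a framing and a propagator $\omega$ such that
$$\omega(x,y)=\left\{\begin{array}{ll}\oout_1(p,x,y)&\mbox{if }\rho(x),\rho(y)>2\eta,\\ \oin_2(x,y)&\mbox{if }\rho(x),\rho(y)<\eps/4,\\ \nu_1(p,y)&\mbox{if }\rho(x)<\eps\rho(y)/2.\end{array}\right.$$
\item The same holds with the indices exchanged, and the two framings and the two propagators coincide over $\partial Q_1=\partial Q_2$. There, unless $x$ and $y$ both have depth less than $\eps/4$ with respect to the same core, $\omega(x,y)$ is given by a formula that does not involve $B_1\times B_2$.
\end{enumerate}
\end{proposition}

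To make these data smooth on $Q$, pull them back by maps of the $Q_i$ that collapse a collar onto the boundary. This changes no integral.

Let $\Gamma$ be a graph with vertex set $V$, and let $S\subset V$. Let $I^\eps_2(\Gamma_S)$ be the form on $B_2$ defined like $I_{\omega_2}(\Gamma_S)$, with $\oin_2$ instead of $\omega_2$. Let $J^\eps(\Gamma/S)$ be the form on $E_1$ obtained by putting the contracted vertex at $p$, the form $\nu_1$ on the edges that contain it and $\oout_1$ on the other ones, and by integrating over the positions of $V\setminus S$. When $S$ is empty, $p$ is an additional isolated vertex and $I_2^\eps(\Gamma_S)=1$.

\begin{lemma}[Splitting formula]
\label{lemsplit}
If $\Gamma$ has at most $N$ vertices and if $\eta=(\eps/2)^{2N+6}$, then, over $Q_1$,
$$I_\omega(\Gamma)=\sum_{S\subset V}J^\eps(\Gamma/S)\wedge I_2^\eps(\Gamma_S).$$
\end{lemma}
\bp
Set $\lambda=2/\eps$ and $\rho_0=\lambda^{-N-3}$. The {\em neck\/} is the region $2\eta<\rho<\eps/4$. In a configuration, say that two vertices are neighbours when the ratio of their depths lies in $[1/\lambda,\lambda]$. The classes of the equivalence relation so generated are called {\em clusters.\/}

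Assume that a cluster lies in the neck, and apply a homothety close to the identity to this cluster only, in the chart $\phi_p$. An edge inside the cluster carries $\mu_\eps$. An edge from a vertex $\phi_p(u)$ of the cluster to a vertex of another cluster with smaller $\rho$ carries $\mu(u)$. The forms on the other edges do not involve the cluster. So the infinitesimal homothety is a non-zero vertical vector in the kernel of all the edge forms. Such configurations do not contribute to the integral along the fibres.

A cluster that contains a vertex such that $\rho_0\leq\rho\leq\lambda\rho_0$ lies in the neck. Hence we only need the configurations in which $\rho<\rho_0$ on a subset $S$ of $V$, and $\rho>\lambda\rho_0$ on $V\setminus S$. For a fixed $S$, they form a product. The edges inside $S$ carry $\oin_2$, the edges outside $S$ carry $\oout_1$, and the other ones carry $\nu_1$. So the integral is a product of two integrals, with the integrands of $J^\eps(\Gamma/S)$ and $I^\eps_2(\Gamma_S)$, over the domains $\rho>\lambda\rho_0$ and $\eta r<\rho_0$.

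These two restrictions can be dropped. A configuration of $E_1$ that violates the first one has a cluster in $0<\rho<\eps/4$. A configuration of $E_2$ that violates the second one has a cluster, for the function $r$, in $r>2$. In both cases the homothety argument applies, by Properties 2 and 3.
\eop

Putting two cores side by side makes $\CB$ and $B\Dd$ homotopy associative H-spaces.

\begin{lemma}
\label{lemadd}
For a cycle $c$ of connected graphs, the class $I(c)$ is primitive. Furthermore, $Z(b)$ only depends on the image of $b$ in $H_j(B\Dd)$.
\end{lemma}
\bp
By Theorem~\ref{thwil}, we may assume that all the valences in $c$ are at least $3$. The product of $E_1$ and $E_2$ is the family over $\{p\}\times B_1\times B_2\subset\partial Q_1$. By Property 5, the proof of Lemma~\ref{lemsplit} applies there to both necks. For a graph $\Gamma$ of $c$, it writes $I_\omega(\Gamma)$ as a sum, over the pairs of disjoint subsets $S_1,S_2$ of $V$, of the products of $I^\eps_1(\Gamma_{S_1})\wedge I^\eps_2(\Gamma_{S_2})$ by an integral over the positions of the $v'$ remaining vertices.

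The integrand of the latter comes from the $e'$ edges that are neither in $\Gamma_{S_1}$ nor in $\Gamma_{S_2}$, and it does not involve $B_1\times B_2$. So this integral vanishes unless $3e'=4v'$. Since $2e'\geq3v'$, this forces $e'=v'=0$. As $\Gamma$ is connected, we get $I_\omega(\Gamma)=I^\eps_1(\Gamma)+I^\eps_2(\Gamma)$. Letting $\eps$ tend to $0$, with Property 1, proves that $I(c)$ is primitive.

The monoid $\pi_0(\CB)$ is a quotient of $\pi_4(SO(4))$, so it is a group. The multiplications by points of $\CB$ therefore permute the components transitively by homotopy equivalences. They preserve the $I(c)$, and they cover maps homotopic to the identity of $B\Dd$. The projection from the component of the unit to $B\Dd$ is a map of connected H-spaces that is an isomorphism in rational homotopy, hence in real homology. The second assertion follows.
\eop

\noindent{\sc Proof of the first two parts of Theorem~\ref{mainth}:}
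By Lemma~\ref{lemadd}, $R_j$ is the image of the homology of the component of the unit, and $z$ vanishes on the decomposable elements of this homology. By the Milnor-Moore theorem \cite[Appendix]{mm}, the spherical classes span the homology modulo the decomposable elements. Since $\pi_j(\CB)\otimes\QQ=\pi_{j-1}(\Dd)\otimes\QQ$, the first part is proved.

For the second part, we may now assume that $B_1=S^i$ and $B_2=S^j$. Let $\zeta_1$ and $\zeta_2$ be the cocycles $\Gamma\mapsto\int_{B_1}I_{\omega_1}(\Gamma)$ and $\Gamma\mapsto\int_{B_2}I_{\omega_2}(\Gamma)$. They represent $z(E_1)$ and $z(E_2)$. Fix a cycle $c$ whose graphs have at most $N$ vertices, and integrate the formula of Lemma~\ref{lemsplit} over $Q_1$. The term $S=\emptyset$ gives zero because $j>0$. Any other term is the product of an integral over the part $r(p)\leq8/\eta$ of $C_{V/S}(E_1)$ and of an integral over $C_S(E_2)$. These two spaces are compact, so Property 1 and the dominated convergence theorem give
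$$\lim_{\eps\to0}\int_{Q_1}I_\omega(c)=(\zeta_1\bullet\zeta_2)(c).$$
Similarly, $\int_{Q_2}I_\omega(c)$ tends to $(-1)^{ij}(\zeta_2\bullet\zeta_1)(c)$, where the sign comes from the exchange of $B_1$ and $B_2$. By Lemma~\ref{lemadd}, $\int_QI_\omega(c)$ does not depend on $\eps$ or $N$. Since $i$ and $j$ have the parities of $\zeta_1$ and $\zeta_2$, the value of $Z$ on the family over $Q$ is $[z(E_1),z(E_2)]$.
\eop

We are left with the proof of Proposition~\ref{propnorm}, and with the third part of the theorem.

\section{Preliminaries on twisted families}
\label{secprel}

Let $\xi\to B$ be an oriented Euclidean vector bundle of rank $4$. A {\em $\xi$-twisted family\/} is a bundle $E\to B$ with fibre $\RR^4$ and structure group $\Dd\rtimes SO(4)$, whose associated vector bundle is $\xi$, equipped with an isomorphism from its vertical tangent bundle to the pull-back of $\xi$. Outside its core, $E$ coincides with $\xi$, and the isomorphism is required to be the canonical one there. The Gauss map $G$ now takes its values in the sphere bundle of $\xi$.

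Let $A$ be a metric connection on $\xi$, with Euler form $\Eu(A)$. Let $\mu_A$ be the global angular form of Chern \cite{che} on the sphere bundle. It is given by a universal $SO(4)$-invariant formula in terms of $A$ and its curvature. It restricts to $\mu$ on the fibres, it is invariant under the antipodal map, and $d\mu_A=-\Eu(A)$. A {\em propagator\/} for $A$ is a symmetric $3$-form $\omega$ on $C_2(E)$ that restricts to $G^*\mu_A$ on the fibrewise boundary and satisfies
$$d\omega=-\Eu(A).$$
For the trivial connection on the trivial bundle, we recover the previous notion.

Propagators exist, and they can be prescribed over $\partial B$. Indeed, $C_2(\RR^4)$ is a compact $8$-manifold with the homotopy type of $S^3$, so its cohomology relative to its boundary vanishes in degrees at most $4$. The same follows for $C_2(E)$, relative to the part of the boundary where the form is prescribed. Hence, if $\omega'$ is any extension of the prescribed values, the closed relative form $d\omega'+\Eu(A)$ has a relative primitive. Subtract it from $\omega'$ and symmetrize.

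\begin{proposition}
\label{propstokes}
Assume that $(\xi,A)$ is pulled back from a manifold of dimension at most $11$. Then, for every graph $\Gamma$,
$$dI_\omega(\Gamma)=\pm I_\omega(\partial\Gamma)-\Eu(A)\wedge I_\omega(\partial'\Gamma),$$
where the sign only depends on the number of edges.
\end{proposition}

For the trivial connection, this formula over $B$ and over $B\times[0,1]$ shows that the classes $I(c)$ are well-defined.

For a graph $\Gamma$ with $v\geq2$ vertices and $e$ edges, let $m(\Gamma)$ be the form on $B$ obtained by putting $\mu_A$ on the edges and integrating along the fibres of $\CS_V(\xi)$. It is an invariant polynomial in the curvature of $A$, and its degree as a form is $3e-4v+5$.

\begin{lemma}
\label{lemhidden}
Under the assumption of Proposition~\ref{propstokes}, $m(\Gamma)=0$ unless $\Gamma$ consists of two vertices joined by an edge.
\end{lemma}
\bp
This is clear for $v=2$. Let $v\geq3$. The first two arguments are those of Kontsevich \cite{kon}. If a vertex has valence at most $1$, it can be moved without changing the direction of any edge, so $m(\Gamma)=0$. If a vertex $a$ has exactly two neighbours $b$ and $b'$, the involution $x_a\mapsto x_b+x_{b'}-x_a$, which is defined almost everywhere, preserves the orientation and exchanges two odd forms. So $m(\Gamma)=0$ again.

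Otherwise $2e\geq3v$ and $v\geq4$, and the degree of $m(\Gamma)$ is at least $v/2+5\geq7$. The invariant polynomials of $\mathfrak{so}(4)$ only give forms whose degrees are multiples of $4$, and those of degree at least $12$ vanish by assumption. Degree $8$ forces $v=6$ and $e=9$. Then $\Gamma$ is $K_{3,3}$ or the triangular prism. Exchanging two vertices on one side of $K_{3,3}$, or the two triangles of the prism, induces three transpositions of edges. Since the permutations of the vertices preserve the orientation of $\CS_V(\RR^4)$, $m(\Gamma)=0$.
\eop

\noindent{\sc Proof of Proposition~\ref{propstokes}:}
Assume first that $\Gamma$ has a vertex of valence at most $1$. The integrand has degree at most $3$ with respect to this vertex, so $I_\omega(\Gamma)=I_\omega(\partial'\Gamma)=0$. The only terms of $\partial\Gamma$ in which this vertex disappears are the contraction of its edge and its removal, and they cancel. So $I_\omega(\partial\Gamma)=0$ too.

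Now let all the valences be at least $2$, and apply the Stokes theorem along the fibres. The differential of the integrand gives $-\Eu(A)\wedge I_\omega(\partial'\Gamma)$. There are two kinds of faces of codimension one.

When a subset $S$ with at least two elements collapses to a point, the contribution is $\pm m(\Gamma_S)\wedge I_\omega(\Gamma/S)$. By Lemma~\ref{lemhidden}, only the edges $S$ contribute. If the collapsing edge is put first, the sign does not depend on this edge, because the permutations of the vertices preserve the orientation. These faces give $\pm I_\omega(\partial\Gamma)$.

When the complement of a proper subset $S$ goes to infinity, the contribution is $\pm m(\Gamma/S)\wedge I_\omega(\Gamma_S)$, where $\Gamma/\emptyset$ is $\Gamma$ with an additional isolated vertex. It vanishes, since $\Gamma/S$ could only be a single edge if $\Gamma$ had a univalent vertex.
\eop

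\section{Simultaneous normalization of the propagators}
\label{secnorm}

This section contains the proof of Proposition~\ref{propnorm}.

\subsection{Squeezing collars}

We first arrange that
\begin{equation}
\label{eqeucl}
\omega_i(x,y)=\mu(y-x)\quad\mbox{when $x$ and $y$ are both outside the core.}
\end{equation}
On the part of $C_2(E_i)$ where $|x|,|y|\geq1$, we have coordinates $t=1/|x|+1/|y|$ and $[0,x,y]\in\CS_{\{0,x,y\}}(\RR^4)$. Multiplying $t$ by $1-\chi(|x|/2)\chi(|y|/2)$ defines a smooth self-map of $C_2(E_i)$, which preserves the boundary and the Gauss map. The pull-back of a propagator under this map is a propagator, and it equals $\mu(y-x)$ when $|x|,|y|\geq2$. Rescaling gives (\ref{eqeucl}).

Let $[0,\frac18[\,\times F$ be a collar of a compact face $F$ of a compact manifold with corners, and let $\eps<\frac18$. The associated {\em squeeze\/} is the map $(t,f)\mapsto(t\chi(t/\eps),f)$, extended by the identity. It is smooth, it is the identity outside $[0,\eps]\times F$, and it projects $[0,\eps/2]\times F$ onto $F$. Its derivative is bounded independently of $\eps$, since this is true for $t\chi(t/\eps)$.

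\subsection{The inner and outer forms}

In $C_2(E_2)$, let $t=r(x)/r(y)$. The set $t<\frac18$ is a collar of the face $C_{\{x\}}(E_2)\times S^3$ where $y$ is at infinity, and the squeeze divides $y$ by $\chi(t/\eps)$. Let $\oin_2$ be the pull-back of $\omega_2$ under this squeeze and the symmetric one, whose supports are disjoint. Property 2 follows from (\ref{eqeucl}) and from the boundary values of $\omega_2$.

For $p$ and $x$ in a fibre of $E_1$, set $\rho'(x)=\psi(8r(x)/r(p))$. Note that $\rho'=1$ on the image of $\phi_p$. Write $x=\phi_p(u)$ and $y=\phi_p(u')$ when this is possible. In $C_{\{p,x,y\}}(E_1)$, each line of the following table describes a collar $t<\frac18$ and its squeeze.
$$\begin{array}{llll}
 & t & \mbox{face} & \mbox{effect of the squeeze}\\[2pt]
s_1 & \rho(x)/\rho(y) & C_{\{p,y\}}(E_1)\times S^3 & \mbox{multiplies $u$ by }\chi(t/\eps)\\
s_3 & \rho(x)+\rho(y) & C_{\{p\}}(E_1)\times\CS_{\{p,x,y\}}(\RR^4) & \mbox{multiplies $u$, $u'$ by }\chi(t/\eps)\\
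s_4 & \rho'(x)/\rho'(y) & C_{\{x\}}(E_1)\times\CS_{\{0,p,y\}}(\RR^4) & \mbox{divides $p$, $y$ by }\chi(t/\eps)
\end{array}$$
In each case, the indicated homothety multiplies $t$ by $\chi(t/\eps)$ and leaves the point of the face unchanged. It creates no new collision, since $\psi(t)\leq2t$. The function $t$ is a smooth positive multiple of the ratio of scales that defines the face, including at the corners. The first two descriptions remain valid when $p$ goes to infinity, because $\phi_p$ commutes with the homotheties there.

Let $s_2$ and $s_5$ be obtained from $s_1$ and $s_4$ by exchanging $x$ and $y$, and set
$$\oout_1=(s_5\circ s_4\circ s_3\circ s_2\circ s_1)^*\,\omega_1(x,y).$$
The supports of $s_1$ and $s_2$ are disjoint, and so are those of $s_4$ and $s_5$. Hence $\oout_1$ is symmetric. On the face $C_{\{p,y\}}(E_1)\times S^3$ of $s_1$, the composite map to $C_{\{x,y\}}(E_1)$ does not involve the factor $S^3$. So the restriction of $\oout_1$ to this face is the pull-back of a form $\nu_1$ on $C_{\{p,y\}}(E_1)$.

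When $\rho(x)\leq\eps\rho(y)/2$, the map $s_1$ projects onto this face, and $\oout_1=\nu_1$. When $|u|,|u'|\leq\eps/4$, the map $s_3\circ s_2\circ s_1$ sends $x$ and $y$ to $p$, with the relative direction that appears in the definition of $\mu_\eps(u,u')$, and $s_4$ and $s_5$ do nothing. This proves Property 3. Property 1 holds because the squeezes have uniformly bounded derivatives and shrinking supports.

\subsection{Gluing}

Since $2\eta<\eps^2/8$, the three open sets of Property 4, together with the set symmetric to the last one, cover the space of pairs. The formulae agree on the overlaps by Properties 2 and 3. So they define a closed symmetric form $\omega$.

Let us check its boundary values. At infinity, $\rho=\rho'=1$. So a point at infinity stays there with the same direction, and a pair of points at infinity is not moved. On the diagonal, only $s_3$ acts. If $\tau(u)$ is the matrix of the framing of $E_1$ in the chart $\phi_p$, then $\oout_1$ has the boundary values associated with the framing $\tau(\chi(2|u|/\eps)u)$. This matrix is a positive scalar for $|u|\leq\eps/4$, so the new framing extends by a positive multiple of the framing of $E_2$. Near the diagonal, $\oin_2=\omega_2$. This proves Property 4.

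Finally, let $|p|=8/\eta$. Then the framing is standard outside the two cores, and it is the given one on each core. Moreover, $\rho'=\psi(\eta r)$ is the depth with respect to the first core. For a pair $(x,y)$, let $\hat x$ be the image of $x$ under the homothety with centre $p$ and ratio $\chi(\rho(x)/\eps\rho(y))$, and the homothety with centre $0$ and ratio $\chi(\rho'(x)/\eps\rho'(y))$. At most one of them differs from the identity. Define $\hat y$ symmetrically. We claim that
$$\omega(x,y)=\left\{\begin{array}{ll}\oin_2(x,y)&\mbox{if }\rho(x),\rho(y)<\eps/4,\\ \oin_1(x,y)&\mbox{if }\rho'(x),\rho'(y)<\eps/4,\\ \mu(\hat y-\hat x)&\mbox{otherwise.}\end{array}\right.$$
The first line is the definition. In the second case, only $s_4$ and $s_5$ act, and they move $x$ and $y$ as in the definition of $\oin_1$.

In the third case, a point of a core has ratio $0$ for this core, so that the formula makes sense. The maps $s_1$ and $s_2$ perform the homotheties with centre $p$. The map $s_3$ only acts when both points are in the image of $\phi_p$, and it does not change the direction of their difference. By (\ref{eqeucl}) and the boundary values of $\omega_1$, dividing $y$ by a ratio, as $s_4$ does, has the same effect on $\omega_1$ as multiplying $x$ by this ratio. The same holds for $s_5$, and the claim follows.

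The claimed formula is symmetric in the two cores. This proves Property 5, and Proposition~\ref{propnorm}.
\eop

\section{Moving the point at infinity}
\label{secinf}

In this section, we prove the third part of Theorem~\ref{mainth}. By the first part, it suffices to show that $\nabla_2z(E)\in R_{j+7}$ for a family $E$ over $B=S^j$.

\subsection{A twisted family over the total space}

Add the point $\infty$ to each fibre of $E$, to get an $S^4$-bundle $\hat E\to B$. Let $f:\hat E\to S^4=\RR^4\cup\{\infty\}$ map the core to $0$, and any other point $x$ to $\chi(|x|/2)x$. The framing identifies the vertical tangent bundle of $\hat E$ with $f^*TS^4$. This identification extends across $\infty$, because $f$ is the identity of each fibre near $\infty$.

For $p\in\hat E$, remove $p$ from its fibre. An exponential map, followed by an inversion, identifies a punctured disc around $p$ with the exterior of the unit disc in $T_{f(p)}S^4$. This identification preserves the orientation if $TS^4$ is given the opposite of its usual one. Call $\xi_0$ this oriented bundle over $S^4$. The complement of an embedded disc in $S^4$ is a standard disc. So we get a bundle over $\hat E$ with structure group $\Dd\rtimes SO(4)$, whose associated vector bundle is $f^*\xi_0$.

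The isomorphisms needed to make it a twisted family form a fibration over $\hat E$ with fibre $\Omega^4SO(4)$. This fibre has finitely many components, which are rationally acyclic. So the fibration is onto in rational homology. By the theorem of Thom on the representability of rational homology classes, there are a closed oriented manifold $M$ of dimension $j+4$ and a smooth map $M\to\hat E$ of degree $\ell\neq0$ that lifts to this fibration. Let $F:M\to S^4$ be its composition with $f$. We obtain an $F^*\xi_0$-twisted family over $M$.

Let $A_0$ be the Levi-Civita connection of $\xi_0$, let $A=F^*A_0$, and let $\bar\omega$ be a propagator for $A$. Define two elements of $\CG^*$ by
$$\alpha(\Gamma)=\int_M\Eu(A)\wedge I_{\bar\omega}(\Gamma)\qquad\mbox{and}\qquad\alpha'(\Gamma)=\int_MI_{\bar\omega}(\Gamma).$$

\begin{lemma}
\label{lemalpha}
The form $\alpha$ is a cocycle, $[\alpha]=\pm2\ell\,z(E)$, and $\delta\alpha'=\pm\nabla\alpha$. Hence $[\nabla\alpha']=\pm2\ell\,\nabla_2z(E)$.
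\end{lemma}
\bp
Integrating the formula of Proposition~\ref{propstokes} over $M$ gives $\delta\alpha'=\pm\nabla\alpha$.

Let $q$ be a regular value of $F$. Over $F^{-1}(q)$, the vector bundle and its connection are trivial, so we have an ordinary family with propagator $\bar\omega$. Trivialise $\xi_0$ over an open disc $U$ that contains $q$ and $\infty$. Our bundle over $f^{-1}(U)$ is then classified by a map to $B\Dd$. The image of $[F^{-1}(q)]$ in $H_j(f^{-1}(U))$ is $\ell\,[f^{-1}(\infty)]$, since $F^{-1}(q)$ and $f^{-1}(\infty)$ are Poincar\'e dual to the pull-backs of the generator of $H^4_c(U)$. The bundle over $f^{-1}(\infty)=B$ is $E$. So, by Lemma~\ref{lemadd}, for every cycle $c$,
$$\int_{F^{-1}(q)}I_{\bar\omega}(c)=\ell\,Z(E)(c).$$
Integrate over $q$ against $\Eu(A_0)$, whose total integral is $\pm2$. We get $\alpha(c)=\pm2\ell\,Z(E)(c)$ for every cycle $c$, and in particular $\alpha$ vanishes on the boundaries. Recall that $Z(E)=z(E)$.
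\eop

\subsection{Untwisting over the frame bundle}

The oriented orthonormal frame bundle of $\xi_0$ is $SO(5)\to S^4$. Let $P\to M$ be its pull-back. It is a closed oriented manifold of dimension $j+10$. Over $P$, the vector bundle is tautologically trivialised, so our twisted family becomes an ordinary family. Let $\gamma$ be a closed $3$-form that generates $H^3(SO(5))$. Let $b\in H_{j+7}(\CB)$ be the image of the Poincar\'e dual of the pull-back of $\gamma$ to $P$.

\begin{lemma}
\label{lemframe}
There is a constant $\kappa\neq0$ such that $Z(b)=\kappa\,[\nabla\alpha']$.
\end{lemma}
\bp
Over $SO(5)\times[0,1]$, let $\tilde A$ be the connection that interpolates linearly between the trivial connection, at time $0$, and the pull-back of $A_0$, at time $1$. Let $\tilde\theta$ be the primitive of $\Eu(\tilde A)$ obtained by integrating from time $0$, and let $\theta$ be its restriction to time $1$. Pull everything back to $P\times[0,1]$, and choose a propagator $\tilde\omega$ for $\tilde A$ that equals $\bar\omega$ at time $1$.

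Since $SO(5)\times[0,1]$ has dimension $11$, Proposition~\ref{propstokes} applies. If $c$ is a cycle, then $\partial'c$ is a cycle and $\partial'\partial'c=0$. Therefore the form
$$I_{\tilde\omega}(c)+\tilde\theta\wedge I_{\tilde\omega}(\partial'c)$$
is closed. At time $0$, it represents the Kontsevich class $I(c)$ of the family over $P$. At time $1$, it equals $I_{\bar\omega}(c)+\theta\wedge I_{\bar\omega}(\partial'c)$. Let $c$ be made of graphs such that $3e-4v=j+7$. Then $I_{\bar\omega}(c)=0$, because it comes from $M$, whose dimension is $j+4$. Hence
$$Z(b)(c)=\pm\int_P\gamma\wedge\theta\wedge I_{\bar\omega}(\partial'c).$$

The integral of $\gamma\wedge\theta$ along the fibres of $SO(5)\to S^4$ is constant, since $d\theta=\Eu(A_0)$ comes from the base. In $H^3(SO(4))=\RR^2$, the restriction of $\gamma$ spans the kernel of the transgression, whereas the restriction of $\theta$ transgresses to the Euler class of $\xi_0$, which is not zero. So they form a basis, and their product is non-zero in $H^6(SO(4))$. Thus $Z(b)(c)=\kappa\,\alpha'(\partial'c)$ with $\kappa\neq0$.
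\eop

By Lemmas~\ref{lemalpha} and~\ref{lemframe}, $Z(b)$ is $\nabla_2z(E)$ times a non-zero number. This class lies in $\CH$, so it equals $z(b)$ and belongs to $R_{j+7}$. The proof of Theorem~\ref{mainth} is complete.
\eop

\section{Comparison with the Grothendieck-Teichm\"uller Lie algebra}
\label{secgrt}

We now deduce Theorem~\ref{thgrowth}. The elements $\sigma_3$ and $\sigma_5$ of Theorem~\ref{thbro} are viewed in $\CH^0$. Set $w=[\sigma_3,\sigma_5]\in\CH^0_8$.

\subsection{The element $w$ comes from trivalent graphs}

The two lemmas below belong to the circle of ideas of \cite{kwz}. We give direct proofs.

\begin{lemma}
\label{lemder}
The operation $\nabla_2$ is an odd derivation of $\CH$, and it vanishes on $\CH^0$ and $\CH^1$.
\end{lemma}
\bp
Let $\alpha$ and $\beta$ be cocycles, with $\delta\alpha'=\nabla\alpha$ and $\delta\beta'=\nabla\beta$. Then $\nabla[\alpha,\beta]=\delta([\alpha',\beta]+[\alpha,\beta'])$, and
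$$\nabla([\alpha',\beta]+[\alpha,\beta'])=[\nabla\alpha',\beta]+(-1)^{|\alpha|}[\alpha,\nabla\beta']+\delta[\alpha',\beta'].$$
The second assertion holds because $\CH$ vanishes in negative degrees.
\eop

\begin{lemma}
\label{lemsix}
There exists $x\in\CH^3_6$ such that $\nabla_2x=w$.
\end{lemma}
\bp
The pentagon is not zero in $\CG$, as all its automorphisms are even on the edges. Let $L\in\CG^*$ be its coefficient. This form is a cocycle: the hexagon vanishes in $\CG$, and the two terms that come from a pentagon with a pendant edge cancel. Its class lies in $\CH^3_1$. Choose $L'$ such that $\delta L'=\nabla L$.

Let $K$ be the complete graph on four vertices, let $T$ be $K$ minus an edge, and let $Y$ be a pentagon with one diagonal. The automorphisms of $K$ are even and transitive on its edges, so $\partial'K=\pm6T$. Contracting an edge of the triangle of $Y$ creates a double edge. Contracting the three other edges gives $T$ with alternating signs. So $\partial Y=\pm T$. Finally, only the deletion of the diagonal turns $Y$ into a pentagon. Hence
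$$(\nabla L')(K)=\pm6L'(\partial Y)=\pm6L(\partial'Y)=\pm6.$$
The graph $K$ is a cycle, and it is the only graph with four vertices and six edges. Therefore $\nabla_2[L]$ is a non-zero multiple of $\sigma_3$. By Lemma~\ref{lemder}, a suitable multiple $x$ of $[[L],\sigma_5]\in\CH^3_6$ satisfies $\nabla_2x=w$.
\eop

\subsection{Proof of Theorem~\ref{thgrowth}}

By Theorem~\ref{thwil}, the part of $\CH$ of dimension $2$ is $\CH^0_3$, and the part of dimension $5$ is $\CH^3_6\oplus\CH^1_5$. So Theorem~\ref{thwat} shows that $\sigma_3\in R_2$, and that $x+x'\in R_5$ for some $x'\in\CH^1_5$. By Lemmas~\ref{lemder} and~\ref{lemsix},
$$w=\nabla_2(x+x').$$
The third part of Theorem~\ref{mainth} gives $w\in R_{12}$. By the second part, $R$ contains the Lie algebra $\mathfrak f=\oplus\,\mathfrak f_g$ generated by $\sigma_3$ and $w$. Thus
$$\mathfrak f_g\subset R_{2g-4}.$$

For $a\in\mathfrak f$ and $y\in R$, we have $[a,y]\in R$ and $\nabla_2[a,y]=[a,\nabla_2y]$. Hence $\nabla_2(R)$ contains the ideal of $\mathfrak f$ generated by $w$, which is $\oplus_{g\geq8}\,\mathfrak f_g$. Thus
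$$\mathfrak f_g\subset\nabla_2(R_{2g-11})\qquad\mbox{for }g\geq8.$$

A Lie subalgebra of a free Lie algebra is free, by the Shirshov-Witt theorem, and $\{\sigma_3,w\}$ is a minimal homogeneous generating set of $\mathfrak f$. So Theorem~\ref{thbro} implies that $\mathfrak f$ is free on two generators of weights $3$ and $8$. The Poincar\'e-Birkhoff-Witt theorem gives $\dim\mathfrak f_g=f_g$. Therefore $R_{2g-4}$ and $R_{2g-11}$ have dimension at least $f_g$ for $g\geq8$, and the first part of Theorem~\ref{mainth} gives the announced ranks.

Every integer $g\geq25$ can be written as $3a+8b$ with $a,b\geq1$, and then $({\rm ad}\,w)^{b-1}({\rm ad}\,\sigma_3)^a(w)$ is a non-zero element of $\mathfrak f_g$. This covers the odd $n\geq45$ and the even $n\geq38$.

Finally, $\sum_{d|g}df_d$ is the sum of the $g^{\rm th}$ powers of the roots of $t^8-t^5-1$. Since $3$ and $8$ are coprime, the positive root $t_0=1.146\dots$ is the only root of maximal modulus. By M\"obius inversion, $f_g$ is equivalent to $t_0^g/g$. Since $\sqrt{t_0}>1.07$, and since $\pi_n(\Dd)$ is a direct summand of $\pi_n(\Diff(S^4))$, the theorem follows.
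\eop

\begin{remark}
The class $w$ gives an element of infinite order in $\pi_{11}(\Diff(S^4))$. It is detected by a cycle of graphs with $9$ vertices and $16$ edges, which are not trivalent. Our method does not decide whether $\sigma_5$ itself belongs to $R$.
\end{remark}

\begin{thebibliography}{KWZ}

\bibitem[BW]{bw} B.~Botvinnik, T.~Watanabe, {\em Brunnian links and Kontsevich graph complex I}, arXiv:2601.08200.

\bibitem[Br]{bro} F.~Brown, {\em Mixed Tate motives over $\mathbb Z$}, Ann. of Math. 175 (2012), 949--976.

\bibitem[CGP]{cgp} M.~Chan, S.~Galatius, S.~Payne, {\em Tropical curves, graph complexes, and top weight cohomology of ${\cal M}_g$}, J. Amer. Math. Soc. 34 (2021), 565--594.

\bibitem[Ch]{che} S.-S.~Chern, {\em A simple intrinsic proof of the Gauss-Bonnet formula for closed Riemannian manifolds}, Ann. of Math. 45 (1944), 747--752.

\bibitem[Ha]{hat} A.~Hatcher, {\em A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983), 553--607.

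\bibitem[KW]{kw} A.~Khoroshkin, T.~Willwacher, {\em Real models for the framed little $n$-disks operads}, arXiv:1705.08108.

\bibitem[KWZ]{kwz} A.~Khoroshkin, T.~Willwacher, M.~\v{Z}ivkovi\'c, {\em Differentials on graph complexes}, Adv. Math. 307 (2017), 1184--1214.

\bibitem[Ko]{kon} M.~Kontsevich, {\em Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Progr. Math. 120, Birkh\"auser (1994), 97--121.

\bibitem[KT]{kt} G.~Kuperberg, D.~Thurston, {\em Perturbative $3$-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem[KR]{krw} A.~Kupers, O.~Randal-Williams, {\em On diffeomorphisms of even-dimensional discs}, J. Amer. Math. Soc. 38 (2025).

\bibitem[Le]{les} C.~Lescop, {\em Splitting formulae for the Kontsevich-Kuperberg-Thurston invariant of rational homology $3$-spheres}, Pr\'epublication de l'Institut Fourier 656 (2004).

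\bibitem[MM]{mm} J.~Milnor, J.~Moore, {\em On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem[Si]{sin} D.~Sinha, {\em Manifold-theoretic compactifications of configuration spaces}, Selecta Math. 10 (2004), 391--428.

\bibitem[Wa1]{wat} T.~Watanabe, {\em Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448.

\bibitem[Wa2]{watadd} T.~Watanabe, {\em Addendum to: Some exotic nontrivial elements of the rational homotopy groups of $\Diff(S^4)$ (homological interpretation)}, arXiv:2109.01609.

\bibitem[Wi]{wil} T.~Willwacher, {\em M.~Kontsevich's graph complex and the Grothendieck-Teichm\"uller Lie algebra}, Invent. Math. 200 (2015), 671--760.

\bibitem[Zi]{ziv} M.~\v{Z}ivkovi\'c, {\em Differentials on graph complexes III: hairy graphs and deleting a vertex}, Lett. Math. Phys. 109 (2019), 975--1054.

\end{thebibliography}

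\end{document}
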